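\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\NN{\mathcal{N}}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\ges{\gtrsim}
\def\Id{\mathrm{Id}}
\def\1{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Anomalous scaling of the displacement in the planar Euclidean matching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the law of a typical edge length in the shortest matching between $n$ red and $n$ blue uniform points in a square of area $n$. By the theorem of Ajtai, Koml\'os and Tusn\'ady, the mean edge length is of order $(\log n)^{1/2}$. We prove that the typical length is only $(\log n)^{5/12+o(1)}$, that it is asymptotically log-normal, and that the moment of order $\gamma\in(0,1]$ is $(\log n)^{\gamma(\gamma+5)/12+o(1)}$. The proof rests on a quantitative linearization of Monge's problem around an arbitrary slope of the Kantorovich potential, which remains valid as the slope approaches the unit circle. We iterate it from the largest scales downwards.
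\end{abstract}

\tableofcontents

\section{Introduction}

We study the microscopic geometry of the classical optimal matching problem in the plane. Let $X_1,\dots,X_n$ (red) and $Y_1,\dots,Y_n$ (blue) be independent uniform points in $\Lambda:=[0,\sqrt n]^2$. Let $\tau$ be a permutation minimizing the total length $\sum_i|X_i-Y_{\tau(i)}|$, and put
\[
 d_i:=|X_i-Y_{\tau(i)}|.
\]
Ajtai, Koml\'os and Tusn\'ady \cite{AKT} proved that for some constants $c,C>0$, with probability tending to one,
\begin{equation}\label{AKT}
 c\,(\log n)^{1/2}\le\frac1n\sum_{i=1}^n d_i\le C\,(\log n)^{1/2}.
\end{equation}
For the quadratic cost, $(\log n)^{1/2}$ is also the size of a typical displacement, because the displacement is close to the gradient of a solution of the Poisson equation \cite{CLPS,AGT,GHO,GH}. For the length, \eqref{AKT} turns out not to describe the typical edge. We first give a simple consequence of our results.

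\begin{corollary}\label{cor}
Fix $\theta>0$ and $a\in(\frac5{12},\frac7{12})$. With probability tending to one,
\begin{itemize}
\item[(i)] all but $\theta n$ edges satisfy $(\log n)^{\frac5{12}-\theta}\le d_i\le(\log n)^{\frac5{12}+\theta}$;
\item[(ii)] the edges shorter than $(\log n)^{\frac7{12}-\theta}$ carry at most a fraction $\theta$ of the total length;
\item[(iii)] the proportion of edges longer than $(\log n)^a$ lies between the two values $(\log n)^{-3(a-\frac5{12})^2\pm\theta}$.
\end{itemize}
\end{corollary}

In particular, almost all of the length in \eqref{AKT} is carried by at most a fraction $(\log n)^{-1/12+o(1)}$ of the edges. Our first main result is the limit law behind (i).

\begin{theorem}\label{theo:clt}
For every $t\in\R$, in probability as $n\to\infty$,
\[
 \frac1n\,\#\Big\{i:\ \log d_i\le\frac5{12}\log\log n+t\sqrt{\frac16\log\log n}\Big\}\ \longrightarrow\ \frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-s^2/2}\,ds.
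\]
\end{theorem}

The second shows that the edge lengths are multifractal.

\begin{theorem}\label{theo:mom}
Let $\chi(\gamma):=\gamma(\gamma+5)/12$. For every $\gamma\in(0,1]$,
\[
 \frac1n\sum_{i=1}^nd_i^{\,\gamma}=(\log n)^{\chi(\gamma)+o(1)},
\]
where $o(1)\to0$ in probability. The lower bound holds for every $\gamma>0$.
\end{theorem}

For instance, the mean squared edge length of the shortest matching is at least $(\log n)^{7/6-o(1)}$, whereas its minimum over all matchings is of order $\log n$. We do not prove the upper bound for $\gamma>1$.

\subsection{Strategy of the proofs}

Let $\varphi$ be a Kantorovich potential. It is $1$-Lipschitz and increases with slope one along every edge. We follow the average $p$ of $\nabla\varphi$ over a square of side $2^k$ as the level $k$ decreases from $K\sim\log n$. This subsection is informal.

\subsubsection{The linearization result}
The length is not strictly convex, so there is no elliptic equation to linearize at the microscopic scale. Ellipticity is created by the fluctuations of the points. We show in Propositions \ref{prop:up} and \ref{prop:low} that where the slope is $p$, the scales below $2^k$ contribute the energy $\kappa\sqrt k\,G(p)$ per unit area. Here $\kappa$ is a constant and $G$ is the concave solution of
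\begin{equation}\label{MA}
 G^2\det(-\nabla^2G)=1\ \text{ in }B_1,\qquad G=0\ \text{ on }\partial B_1 .
\end{equation}
The error is at most $k^{2/5}G(p)$. It is essential that it carries the factor $G(p)$, because this factor will be a negative power of $\log n$.

The two bounds match, so $\varphi$ must almost saturate the inequality between two consecutive levels. This yields Theorem \ref{theo:lin}: between the levels $k$ and $(1-\delta)k$, the increment of $\varphi$ is close to the solution of a linear Poisson equation with coefficient matrix $-\kappa\sqrt k\,\nabla^2G(p)$.

\subsubsection{The iteration}
Fix the points and choose a location uniformly at random. The slopes around this location form a martingale. By the linearization result, in the time $\log(K/k)$ its covariance is $\frac12G\,(-\nabla^2G)^{-1}$. It\^o's formula then gives $\log G(p)$ the drift $-\frac12-\frac\alpha4$ and the variance $\frac\alpha2$, where
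\[
 \alpha:=G^{-1}\,\nabla G\cdot(-\nabla^2G)^{-1}\nabla G.
\]
The slope is thus driven to the unit circle, where $G\sim(1-|p|)^{3/4}$ and $\alpha\to3$. The coefficient matrix becomes very anisotropic there. The ellipse of unit area adapted to it has a long axis of order $G^{-1/3}$, and this is the length of the edges (Lemma \ref{lem:edges}). Hence $\log d_i$ has drift $\frac13\cdot\frac54=\frac5{12}$ and variance $\frac19\cdot\frac32=\frac16$, during a total time $\log K\approx\log\log n$.

\subsection{Comparison with earlier work}

The plan of combining a one-step linearization with an iteration through the scales comes from Goldman, Huesmann and Otto \cite{GHO}, who carried it out for the quadratic cost. In their iteration the displacement is shifted at each step and the shifts add up. In ours the frame is changed by a matrix of determinant one at each step, and the effects multiply. Their harmonic approximation theorem was extended to powers larger than one in \cite{Koch,GKT}, and used in \cite{HMO} to exclude stationary locally optimal matchings for these powers. These works need strict convexity and leave out the length. For the length, Holroyd \cite{Hol} raised the possibility that the partner of a typical point escapes to infinity as $n\to\infty$; see also \cite{HJW}. Theorem \ref{theo:clt} gives the rate and the law of this escape.

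The limit of the normalized cost was found in \cite{AST} for the quadratic cost. It was recently found for all finite powers, on the torus, by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}, who identify it through a deterministic nonlinear profile. That is the closest earlier work, and we claim no novelty for the leading-order cost or for describing it by a profile. The total cost does not determine the typical edge, since by Corollary \ref{cor} typical edges contribute a vanishing part of it. For this reason we need estimates that are local, come with a rate, and are uniform near $\partial B_1$. We prove them from scratch, and \eqref{AKT} is the only result on matchings that we use.

Two further ideas are borrowed. Scale-by-scale homogenization in the critical dimension, with a geometric Brownian motion as a source of intermittency, was developed for a linear drift-diffusion equation in \cite{CMOW,OW}. The way we use $G$ along a martingale is the Bellman function method of Burkholder \cite{Bur}.

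\section{Preliminaries}

\subsection{Notation}

We write $A\les B$ or $A=O(B)$ for inequalities up to a constant, and $A\sim B$ if $A\les B\les A$. Constants $c,C>0$ are universal, except that they may depend on the fixed exponents $\beta,\gamma,\theta$ of Section \ref{sec:disp}. The number $n$ is always large. We set
\[
 K:=\lfloor\tfrac14\log_2n\rfloor,\quad \eps:=e^{-(\log K)^2},\quad h:=\lceil(\log K)^3\rceil,\quad k_*:=e^{(\log K)^{1/3}},\quad \kappa:=\Big(\frac{\log2}{\pi}\Big)^{1/2}.
\]
We use without further comment that for all fixed $c,C>0$,
\[
 K^C\le\eps^{-c},\qquad \eps^{-C}\le e^{ch},\qquad h^C\le k_*^{\,c},\qquad \log k_*=o\big(\sqrt{\log K}\big).
\]
We shift the standard dyadic grid by a uniform vector in $[0,2^K)^2$, independent of the points. Let $\Lambda'$ be the union of the grid squares of side $2^K$ contained in $\Lambda$, so that $|\Lambda\setminus\Lambda'|\les n^{3/4}$. A \emph{square of level $k\le K$} is a grid square $Q\subset\Lambda'$ of side $2^k$. Given $Q$, we denote by $\av{F}_{k'}$ the mean of $F(q)$ over the squares $q\subset Q$ of level $k'$, and omit the index when it is clear. We put
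\[
 \partial^hQ:=\{x\in Q:\ \mathrm{dist}(x,\partial Q)\le2^{k-h+2}\}.
\]
We fix a cutoff $\eta=\eta_Q\in C_c^\infty(Q;[0,1])$ which equals $1$ on $Q\setminus\partial^hQ$, vanishes within distance $2^{k-h}$ of $\partial Q$, and satisfies $|\nabla\eta|\le2^{h-k}$.

Let $\rho$ be a smooth radial probability density supported in $B_1$. We write $\rho_t:=4^{-t}\rho(2^{-t}\cdot)$, and $f_t:=f*\rho_t$ for Lipschitz $f$. For a matrix $S$ we denote by $|S|$ its operator norm and put $\rho_t^S:=\rho_t(S^{-1}\cdot)$. Finally, $\omega(t):=\min(t,t^2)$.

\subsection{Elliptic estimates}

We begin with equation \eqref{MA}. Its boundary exponent is classical \cite{LM}; we need slightly finer information. Put $\sigma:=1-|p|^2$.

\begin{lemma}\label{lem:G}
Equation \eqref{MA} has a radial, concave, nonnegative solution $G\in C(\bar B_1)\cap C^\infty(B_1)$. For $p\in B_1$ let
\[
 S_p:=(-G\nabla^2G)^{1/2}(p),\qquad b_p:=S_p^{-1}\nabla G(p),\qquad\alpha(p):=|b_p|^2 .
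\]
Then $\det S_p=1$, the radial eigenvalue of $S_p$ is $\sim\sigma^{-1/4}$, and
\begin{equation}\label{Gasy}
 G(p)\sim\sigma^{3/4},\qquad|S_p|\sim G(p)^{-1/3},\qquad0\le3-\alpha(p)\les G(p).
\end{equation}
The convex function
\[
 H_p(z):=1+b_p\cdot z-\frac{G\big(p+G(p)S_p^{-1}z\big)}{G(p)}
\]
is defined at least for $|z|\le c$, and there $H_p(z)=\frac12|z|^2+O(|z|^3)$. On its whole domain $H_p(z)\ges\omega(|z|)$, and for $|y|\le c$,
\begin{equation}\label{young}
 H_p(z)-z\cdot y+\tfrac12|y|^2\ge c\,\omega(|z-y|)-C|y|^3 .
\end{equation}
\end{lemma}

\begin{proof}
With $r=|p|$ and $g=-G'(r)$, the equation reads $G^2gg'=r$. For $G=f(r^2)$ it is equivalent to
\[
 f'(t)=-\frac12\Big(\int_0^1f(st)^{-2}ds\Big)^{1/2}.
\]
Picard iteration gives a smooth solution with $f(0)=1$ for as long as $f>0$. Since $f'\le-\frac12$, it reaches $0$ at a finite $t=R^2$. Then $G(r):=f(R^2r^2)/R$ solves \eqref{MA}, and it is concave because $g,g'>0$.

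The equation gives $(g^3/3)'=r(1/G)'$. Since $\alpha=g^2/(Gg')=Gg^3/r$, integration by parts yields
\begin{equation}\label{alpha}
 \alpha=\frac{Gg^3}{r}=3-\frac{3G(r)}{r}\int_0^r\frac{ds}{G(s)}.
\end{equation}
For $r\ge\frac12$ we have $g\ges1$, so the integral is $\les1+|\log G(r)|$. Hence $Gg^3\to3$ as $r\to1$, and so $G\sim\sigma^{3/4}$. The integral is therefore bounded, which gives the estimate on $\alpha$. For $r\ge\frac12$ the equation further gives $g\sim\sigma^{-1/4}$, $g'\sim\sigma^{-5/4}$ and $|g''|\les\sigma^{-9/4}$. The radial eigenvalue of $S_p^2$ is $Gg'\sim\sigma^{-1/2}$. This proves \eqref{Gasy}.

Let $v=G(p)S_p^{-1}z$. Then $|p\cdot v|\les\sigma|z|$ and $|v|^2\les\sigma|z|^2$. For $|z|\le c$, the function $[0,1]\ni t\mapsto1-|p+tv|^2$ thus stays comparable to $\sigma$, and its first two derivatives are $O(\sigma|z|)$ and $O(\sigma|z|^2)$. By the chain rule, the third derivative of $t\mapsto G(p+tv)$ is $O(G(p)|z|^3)$. This gives the expansion of $H_p$, and $H_p\ges\omega(|z|)$ follows by convexity.

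For \eqref{young}, fix a large constant $A$. If $|z|\le A|y|$, use the expansion. Otherwise $|z\cdot y|\le\frac12H_p(z)$ and $|z-y|\le2|z|$.
\end{proof}

Since $p+G(p)S_p^{-1}z\in\bar B_1$ for all $|z|\le c$, we also have
\begin{equation}\label{cone}
 |x|-p\cdot x\ges G(p)\,|S_p^{-1}x|\qquad\text{for all }x\in\R^2 .
\end{equation}
We mostly work in the disc $D:=\{|p|\le1-\eps\}$. There $G\ges\eps^{3/4}$, $|S_p|=|S_p^{-1}|\les\eps^{-1/4}$ and $|\nabla\log G|\les\eps^{-1}$.

Next, for $t\ge s+1$ let $\Gamma=\Gamma_{s,t}$ be the radial solution of $-\Delta\Gamma=\rho_s-\rho_t$ which vanishes outside $B_{2^t}$. The formula $\nabla\Gamma(x)=-\frac{x}{2\pi|x|^2}\int_{B_{|x|}}(\rho_s-\rho_t)$ gives
\begin{gather}
 \|\nabla\Gamma\|_\infty+\|\nabla^2\Gamma\|_2\les2^{-s},\qquad\|\Gamma\|_2+\|\nabla\Gamma\|_1\les2^t,\label{Gam1}\\
 2\int\nabla\Gamma\otimes\nabla\Gamma=\Big(\frac{\kappa^2}2(t-s)+O(1)\Big)\Id,\qquad 2\Gamma=\kappa^2(t-s)+O(h)\ \text{ on }B_{2^{s+h}}.\label{Gam2}
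\end{gather}
We allow $s=-\infty$, meaning that $\rho_s$ is the Dirac mass. The second bound in \eqref{Gam1} still holds in that case.

\begin{lemma}\label{lem:div}
Let $S$ be symmetric and positive with $\det S=1$, and let $t\ge s+1$. Let $F$ be supported in $SB_{2^t}$, with $\int F=0$, $\|F\|_1\le2$ and $\|F\|_\infty\les4^{-s}$. Then $F=-\nabla\cdot(SW)$ for a field $W$ supported in $SB_{2^{t+1}}$, with $\|W\|_\infty\les2^{-s}$ and $\|W\|_2^2\les t-s$.
\end{lemma}

\begin{proof}
By a change of variables we may assume $S=\Id$. Take
\[
 W:=\nabla\Gamma_{-\infty,s}*F+\nabla\Gamma_{s,t}*F+\int\!\!\int_0^1F(z)\,z\,\rho_t(\cdot-rz)\,dr\,dz.
\]
The negative divergences of the three terms are $F-F*\rho_s$, $F*\rho_s-F*\rho_t$ and $F*\rho_t$. The bounds follow from Young's inequality, \eqref{Gam1} and \eqref{Gam2}.
\end{proof}

\subsection{The optimal transport problem}

Let $\mu:=\sum_i\delta_{X_i}$, $\nu:=\sum_i\delta_{Y_i}$ and $\xi:=\nu-\mu$. Orient the edges from red to blue. Let $|j|$ be the sum of their length measures, and let the flux $j$ be the vector measure whose density with respect to $|j|$ is the unit tangent. Writing $\partial_s$ for the derivative along the edges, we have $\xi(f)=\int\partial_sf\,d|j|$ for Lipschitz $f$, and $\xi(f)=\int\nabla f\cdot dj$ for smooth $f$.

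By Kantorovich duality there is a $1$-Lipschitz function $\varphi$ on $\R^2$ with $\partial_s\varphi=1$ on every edge. We fix one and put $u:=(1-\eps)\varphi$. For a square $Q$ of level $k$ we define its slope and its mass density,
\[
 P(Q):=\fint_Q\nabla u\in D,\qquad Z(Q):=G(P(Q)),\qquad M(Q):=\frac{|j|(Q)}{|Q|},
\]
and two nonnegative local energies,
\[
 T(Q,p):=\frac1{|Q|}\int_Q\big(d|j|-p\cdot dj\big)\quad(|p|\le1),\qquad E(Q):=\frac1{|Q|}\int_Q\big(d|j|-\nabla u_{k-3h}\cdot dj\big).
\]
If $f$ is $2$-Lipschitz and $|f|\le2^{k-3h+1}$, the product rule gives
\begin{equation}\label{loc}
 \Big|\int_Q\partial_sf\,d|j|-\xi(\eta f)\Big|\le\eps\,|j|(Q)+2\,|j|(\partial^hQ).
\end{equation}

\subsection{Stochastic estimates}

Apart from \eqref{AKT}, everything we need to know about the points is in the next lemma. It holds for all slopes at once, so we may later apply it to slopes that depend on the points.

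\begin{lemma}\label{lem:noise}
Condition on the grid, and let $Q$ be a square of level $k\ge h^{20}$. There is a random variable $e(Q)\ge0$ with $\EE\,e(Q)\le\eps$ such that the following holds for every $p\in D$ and every level $k'\in[k/2,k-5h]$. We write $S=S_p$ and $m=k-k'$, and $q$ runs over the squares of level $k'$ in $Q$.
\begin{itemize}
\item[(a)] There are vectors $N_q$ with
\begin{equation}\label{cov}
 |N_q|\les h\sqrt m,\qquad\Big|\av{N_q\otimes N_q}-\frac{\kappa^2m}2\Id\Big|\les h+e(Q),
\end{equation}
such that for every $1$-Lipschitz $f$,
\[
 \Big|\frac{\xi\big(\eta(f_{k'-3h}-f_{k-3h})\big)}{|Q|}-\Big\langle S\Big(\fint_q\nabla f-p\Big)\cdot N_q\Big\rangle\Big|\les h\fint_Q|S(\nabla f-p)|+e(Q).
\]
\item[(b)] For every $1$-Lipschitz $f$,
\[
 \frac{\xi\big(\eta(f-f_{k-3h})\big)}{|Q|}\le C\Big(k\fint_Q|S(\nabla f-p)|+G(p)+e(Q)\Big).
\]
\item[(c)] If $e(Q)<1$, there is $\zeta\in C_c^\infty(Q)$ with $|S\nabla\zeta|\les m$, $|\nabla^2\zeta|\le\eps2^{-k'}$,
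\[
 \fint_Q|S\nabla\zeta|^2\le\kappa^2m+Ch\qquad\text{and}\qquad\frac{\xi(\zeta)}{|Q|}\ge\kappa^2m-Ch.
\]
\item[(d)] If $e(Q)<1$, then $\mu(Q)\le2|Q|$ and $\mu(Q\setminus\partial^hQ)\ge(1-\eps)|Q|$. Moreover, there are at most $C|Q|/k$ pairs of a red point $x\in Q$ and a blue point $y\in Q$ with $|S^{-1}(y-x)|\le k$ and $|y-x|\le k^{-2}|S|$.
\end{itemize}
\end{lemma}

\begin{proof}
{\sc Step 1.} {\sc Reductions.} Call a nonnegative random variable \emph{negligible} if it depends only on the points in $Q$ and has expectation at most $\eps^{-C}e^{-ch}$. An event is negligible if its indicator is. We show that for fixed $p$ and $k'$ the statements hold with a negligible $e(Q)$, even if the two thresholds in the last claim of (d) are doubled.

This suffices. There is a set of at most $\eps^{-C}$ slopes $p'\in D$ such that every $p\in D$ satisfies $|p-p'|+|S_p-S_{p'}|\le\eps^2$ for one of them. Then $S_p^{-1}S_{p'}=\Id+O(\eps)$ and $G(p)\sim G(p')$. So the statements for $p'$ imply those for $p$, after replacing $N_q$ by $S_p^{-1}S_{p'}N_q$ and adding $\eps/2$ to $e(Q)$. It remains to sum the negligible variables over $p'$ and $k'$.

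We may also assume that $\mu$ and $\nu$ are independent Poisson processes of unit intensity. Indeed, the law of the red points in $Q$ has density
\[
 \frac{\PP\big(\mathrm{Poi}(n-|Q|)=n-i\big)}{\PP\big(\mathrm{Poi}(n)=n\big)}\les1
\]
with respect to the Poisson law, on configurations with $i$ points. The same holds for the blue points. For a Poisson process and a function with $\|F\|_\infty\les1$ and $\|F\|_2^2\les V$, we have
\begin{equation}\label{laplace}
 \EE\exp\Big(t\big(\mu(F)-\textstyle\int F\big)\Big)\le e^{Ct^2V}\qquad\text{for }|t|\le2.
\end{equation}
Hence a deviation of size $a$ has probability at most $2\exp(-c\min(a^2/V,a))$.

\medskip
{\sc Step 2.} {\sc Proof of (a).} Let $\Gamma:=\Gamma_{k'+h,k-3h}$ and
\begin{equation}\label{defw}
 w:=\Gamma(S^{-1}\cdot)*(\eta\xi),\qquad N:=S\nabla w=(\nabla\Gamma)(S^{-1}\cdot)*(\eta\xi).
\end{equation}
Thus $w$ solves $-\nabla\cdot(S^2\nabla w)=(\rho^S_{k'+h}-\rho^S_{k-3h})*(\eta\xi)$. All kernels in this proof are supported in $B_{2^{k-2h}}$, so their convolutions with $\eta\xi$ are supported in $Q$. By \eqref{Gam2},
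\[
 \EE\fint_QN\otimes N=\frac{\kappa^2m}2\Id+O(h).
\]
By \eqref{laplace}, $\EE|N(x)|^4\les m^2$. Since $N$ has range of dependence $2^{k-2h+1}$, the average $\fint_QN\otimes N$ has variance $\les m^22^{-4h}$.

Put $N_q:=\fint_qN\,\1_{\{|N|\le h\sqrt m\}}$. By Poincar\'e's inequality, \eqref{Gam1} and \eqref{laplace},
\[
 \EE\Big\langle\fint_q|N-N_q|^2\Big\rangle\les|S|^24^{-h}+e^{-ch}.
\]
This proves \eqref{cov}.

Apply Lemma \ref{lem:div} to $\rho_{k'-3h}-\rho^S_{k'+h}$ and to $\rho^S_{k-3h}-\rho_{k-3h}$. We obtain $W$ with $\|W\|_\infty\les1$ and $\|W\|_2^2\les h$ such that
\[
 \rho_{k'-3h}-\rho_{k-3h}=-\nabla\cdot\Big(S\big((\nabla\Gamma)(S^{-1}\cdot)+W\big)\Big).
\]
The left-hand side is even and annihilates affine functions. So with $R:=W*(\eta\xi)$,
\[
 \xi\big(\eta(f_{k'-3h}-f_{k-3h})\big)=\int_QS(\nabla f-p)\cdot(N+R).
\]
We have $|S(\nabla f-p)|\le2|S|$. Hence replacing $N$ by $N_q$ on each $q$, and $R$ by $R\,\1_{\{|R|\le h\}}$, changes the average over $Q$ by at most a negligible variable that does not depend on $f$. For $R$ this uses \eqref{laplace} with $V=h$. This gives (a).

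\medskip
{\sc Step 3.} {\sc Proof of (b).} Let $v(x):=f(x)-p\cdot x$, and let $\hat p$ be a unit vector with $p=|p|\hat p$. For $z\in SB_1(2\hat p)$, the component of $z$ along $\hat p$ is $\sim\sigma^{-1/4}$ and the other component is $O(\sigma^{1/4})$. Thus $|z|-p\cdot z\les G(p)$, and since $f$ is $1$-Lipschitz,
\[
 v(x+z)-CG(p)\le v(x)\le v(x-z)+CG(p).
\]
We average over $z$ with the densities $\vartheta^\pm:=\rho(S^{-1}\cdot\mp2\hat p)$, using the upper bound at blue points and the lower bound at red points. By Lemma \ref{lem:div}, write
\[
 \vartheta^\pm-\rho_0^S=-\nabla\cdot(SW^\pm),\qquad\rho_0^S-\rho_{k-3h}=-\nabla\cdot(SW^0).
\]
All three fields are bounded, $W^\pm$ have supports of area $O(1)$, and $\|W^0\|_2^2\les k$. Since $f-f_{k-3h}=v-v_{k-3h}$, we get
\[
 \xi\big(\eta(f-f_{k-3h})\big)\le\int_QS\nabla v\cdot R'+CG(p)\,(\mu+\nu)(Q),
\]
where $R':=W^0*(\eta\xi)+W^-*(\eta\nu)-W^+*(\eta\mu)$ has mean $O(1)$. By \eqref{laplace}, both $|S|\fint_Q|R'|\1_{\{|R'|>k\}}$ and $((\mu+\nu)(Q)/|Q|-3)_+$ are negligible. This gives (b).

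\medskip
{\sc Step 4.} {\sc Proof of (c).} Take $\zeta:=w*\rho_{k'+h}$. By \eqref{laplace}, $\EE\,e^{|N(x)|}\le e^{Cm}$, and by Jensen's inequality the same holds for averages of $|N|$. A union bound shows that with probability at least $1-e^{-m}$, the average of $|N|$ is $\les m$ on all the squares of level $k'+h$ in $Q$. In that case $|S\nabla\zeta|\les m$ and $|\nabla^2\zeta|\les|S|\,m\,2^{-k'-h}$.

The $L^2$ bound follows from $\|S\nabla\zeta\|_2\le\|N\|_2$ and Step 2. Finally, $\xi(\zeta)$ is a quadratic form in $\xi$ with kernel $F(x-y)\eta(y)$, where $F:=\Gamma(S^{-1}\cdot)*\rho_{k'+h}$. By \eqref{Gam2} its mean is $2F(0)\int\eta=(\kappa^2m+O(h))|Q|$. By \eqref{Gam1} its variance is $\les|Q|(\|F\|_2^2+F(0)^2)\les4^{-3h}|Q|^2$. Chebyshev's inequality concludes.

\medskip
{\sc Step 5.} {\sc Proof of (d).} The admissible differences $y-x$ form a set of area $O(1/k)$, as one sees in the coordinates $S^{-1}(y-x)$. So the number of pairs has mean $O(|Q|/k)$ and variance $O(|Q|)$. All three claims follow from Chebyshev's inequality.
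\end{proof}

We collect the errors attached to a square $Q$ of level $k\ge h^{20}$ in
\[
 r_0(Q):=\eps M(Q)+\frac{|j|(\partial^hQ)}{|Q|}+K\,e(Q),\qquad r(Q):=\sum_{k'=h^{20}}^k\av{r_0}_{k'} .
\]
Thus $r(Q)\ge r_0(Q)+\av{r}_{k'}$ for $h^{20}\le k'<k$. We call $Q$ \emph{regular} if $r(Q)\le\eps^{7/8}$. In that case $r(Q)\les\eps^{1/8}G(p)$ for every $p\in D$. Let $\NN$ be the union of the squares of level at least $h^{20}$ which are not regular.

Because of the random shift, a given point lies in $\partial^hQ$ for some $Q$ of level $k$ with probability $\les2^{-h}$. So the expectation of $\sum_Q|Q|\,r(Q)$, summed over one level and restricted to the event \eqref{AKT}, is $\les K^2\eps n$. By Markov's inequality, with probability tending to one,
\begin{equation}\label{event}
 |j|(\R^2)\sim n\sqrt K\qquad\text{and}\qquad|\NN|\le\eps^{1/9}n .
\end{equation}
\emph{From now on we assume \eqref{event}, and the argument is deterministic.}

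\section{The linearization result}

\subsection{The upper bound}

Let $Q$ be a square of level $k\ge h^{20}$, and write $p=P(Q)$, $S=S_p$, $Z=Z(Q)$ and $H=H_p$. For $q\subset Q$ of level $k'$ we introduce the normalized increment of the slope,
\[
 z_q:=Z^{-1}S\big(P(q)-p\big).
\]
Since $\av{z_q}=0$, the definition of $H$ gives
\begin{equation}\label{breg}
 \av{Z(q)}=Z\big(1-\av{H(z_q)}\big).
\end{equation}
In the same way, $H(Z^{-1}S(\nabla u-p))$ has average at most $1$ on $Q$. As $|z|\les1+H(z)$, we deduce
\begin{equation}\label{L1}
 \fint_Q|S(\nabla u-p)|\les Z .
\end{equation}
Now $|Q|\,(E(Q)-\av{E(q)})=\int_Q\nabla(u_{k'-3h}-u_{k-3h})\cdot dj$. So \eqref{loc}, Lemma \ref{lem:noise}(a) and \eqref{L1} give, for $k'\in[k/2,k-5h]$,
\begin{equation}\label{twoscale}
 E(Q)\le\av{E(q)}+Z\av{z_q\cdot N_q}+ChZ+Cr_0(Q).
\end{equation}

\begin{proposition}\label{prop:up}
For every square $Q$ of level $k\ge k_*/2$,
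\[
 E(Q)\le\big(\kappa\sqrt k+k^{2/5}\big)Z(Q)+Cr(Q).
\]
\end{proposition}

\begin{proof}
Let $A_k:=\kappa\sqrt k+C_1(hk^{1/3}+h^{20})$ with a large constant $C_1$. We prove by induction on $k\ge h^{20}$ that $E(Q)\le A_kZ(Q)+C_1r(Q)$. This implies the claim.

Since $\partial_su=1-\eps$, we have $|Q|E(Q)=\eps|j|(Q)+\int_Q\partial_s(u-u_{k-3h})\,d|j|$. By \eqref{loc}, Lemma \ref{lem:noise}(b) and \eqref{L1}, it follows that $E(Q)\les kZ+r_0(Q)$. This settles the case $k\le2h^{20}$.

For larger $k$ take $m=\lceil k^{2/3}\rceil$ and $k'=k-m$. By \eqref{twoscale}, the induction hypothesis and \eqref{breg},
\[
 E(Q)\le Z\Big(A_{k'}+\av{z_q\cdot N_q-A_{k'}H(z_q)}+Ch\Big)+Cr_0(Q)+C_1\av{r}.
\]
We apply \eqref{young} with $y=N_q/A_{k'}$, which satisfies $|y|\les hk^{-1/6}$. Together with \eqref{cov} and $A_{k'}\ge\kappa\sqrt{k'}$, this gives
\[
 \av{z_q\cdot N_q-A_{k'}H(z_q)}\le\frac{\av{|N_q|^2}}{2\kappa\sqrt{k'}}\big(1+Chk^{-1/6}\big)\le\kappa\big(\sqrt k-\sqrt{k'}\big)+Ch+Ce(Q).
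\]
The constants $C$ do not depend on $C_1$, and $k^{1/3}-k'^{1/3}\ge\frac13$. So the induction closes if $C_1$ is large.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:low}
For every square $Q$ of level $k\ge k_*/2$ and every $p\in D$,
\[
 T(Q,p)\ge\big(\kappa\sqrt k-k^{2/5}\big)G(p)-Cr(Q).
\]
\end{proposition}

\begin{proof}
Let $a_k:=(\kappa\sqrt k-k^{1/3}-h^{20})_+$. We prove by induction on $k\ge h^{20}$ that $T(Q,p)\ge a_kG(p)-C_1r(Q)$ for all $p\in D$. Since $T\ge0$, this is trivial if $a_k=0$, which includes $k\le2h^{20}$. It is also trivial if $e(Q)\ge1$, since then $r(Q)\ge K$.

Otherwise take $m=\lceil k^{1/4}\rceil$ and $k'=k-m$. With $\zeta$ from Lemma \ref{lem:noise}(c), let
\[
 \psi:=\frac{G(p)}{\kappa\sqrt k}\,\zeta,\qquad v_q:=\fint_q\nabla\psi,\qquad\tilde z_q:=G(p)^{-1}S_pv_q .
\]
Then $\av{\tilde z_q}=0$ and $|\tilde z_q|\les k^{-1/4}$. In particular $|p+v_q|\le1$, so $(1-\eps)(p+v_q)\in D$. On $q$ this vector differs from $p+\nabla\psi$ by $O(\eps)$. Since $\int\nabla\psi\cdot dj=\xi(\psi)$, we get
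\[
 T(Q,p)\ge\big\langle T\big(q,(1-\eps)(p+v_q)\big)\big\rangle+\frac{\xi(\psi)}{|Q|}-C\eps M(Q).
\]
The function $G$ is radially decreasing. So by the induction hypothesis, the first term is at least
\[
 a_{k'}\av{G(p+v_q)}-C_1\av r=a_{k'}G(p)\big(1-\av{H_p(\tilde z_q)}\big)-C_1\av r .
\]
By Lemma \ref{lem:G} and Lemma \ref{lem:noise}(c),
\[
 \av{H_p(\tilde z_q)}\le\frac{m}{2k}+\frac{Ch}{k},\qquad\frac{\xi(\psi)}{|Q|}\ge G(p)\,\frac{\kappa m-Ch}{\sqrt k}.
\]
Using $0\le a_{k'}\le\kappa\sqrt k$, we conclude that
\[
 T(Q,p)\ge\Big(a_{k'}+\frac{\kappa m}{2\sqrt k}-\frac{Ch}{\sqrt k}\Big)G(p)-Cr_0(Q)-C_1\av r .
\]
The bracket is at least $a_k$. Indeed, $\frac{m}{2\sqrt k}=\sqrt k-\sqrt{k'}+O(1/k)$, while $k^{1/3}-k'^{1/3}\ge\frac13k^{-5/12}$ is much larger than $h/\sqrt k$.
\end{proof}

\subsection{Choice of good squares}

The two propositions involve slopes at levels that differ by a multiple of $h$. To compare them, we need squares on which the slope varies little over these levels. For $Q$ of level $k\ge4h$ let
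\[
 \Delta(Q):=\log Z(Q)-\av{\log Z(q)}_{k-4h}.
\]
This is nonnegative because $\log G$ is concave. We call $Q$ \emph{flat} if $\Delta(Q)\le k^{-1/4}$. We call it \emph{good} if it is flat and regular and $k\ge k_*$.

\begin{lemma}\label{lem:pigeon}
Consider any probability distribution on the squares of level $k\ge k_*$, and any set of at least $k^{9/10}$ levels in $[k/2,k]$. For one of these levels $k'$, the mean proportion of sub-squares of level $k'$ which are not flat is at most $k^{-1/2}$.
\end{lemma}

\begin{proof}
For each $Q$ of level $k$, the sum $\sum_{k'}\av{\Delta}_{k'}$ telescopes along the residue classes modulo $4h$. It is therefore at most $4h\cdot C\log(1/\eps)\le h^2$. By Markov's inequality, the proportions of non-flat squares add up to at most $h^2k^{1/4}$ over all $k'\in[k/2,k]$. Average over $Q$ and choose the best $k'$.
\end{proof}

Let $Q$ be a good square of level $k$ and $Z=Z(Q)$. For $q\subset Q$ of level $k-4h$ we put $p_q:=\fint_q\nabla u_{k-3h}\in D$. We call $q$ \emph{typical} if $Z/2\le G(p_q)\le2Z$.

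\begin{lemma}\label{lem:good}
In a good square, the proportion of non-typical $q$ is $\les k^{-1/4}$, and
\begin{equation}\label{goodE}
 E(Q)\ge\big(\kappa\sqrt k-Ck^{2/5}\big)Z,\qquad\av{T(q,p_q)}\les\sqrt k\,Z .
\end{equation}
\end{lemma}

\begin{proof}
For grid squares $q,q'$ of side $2^{k-4h}$ let $\Pi(q,q'):=\fint_q\int_{q'}\rho_{k-3h}(x-y)\,dy\,dx$. This is a symmetric stochastic matrix, and $p_q=\sum_{q'}\Pi(q,q')P(q')+O(2^{-h})$. Only a fraction $O(2^{-h})$ of the squares $q\subset Q$ interact through $\Pi$ with the complement of $Q$. By concavity of $\log G$ and flatness,
\[
 \av{\log G(p_q)}\ge\av{\log Z(q)}-\eps\ge\log Z-2k^{-1/4}.
\]
Moreover $\av{p_q}=P(Q)+O(2^{-h})$, so $\av{G(p_q)}\le(1+\eps)Z$. Thus $t_q:=G(p_q)/Z$ satisfies $\av{t_q-1-\log t_q}\les k^{-1/4}$, which gives the first claim. By Jensen's inequality we also have $\av{t_q}\ge1-2k^{-1/4}$.

On $q$ we have $|\nabla u_{k-3h}-p_q|\les2^{-h}$. Hence $E(Q)=\av{T(q,p_q)}+O(r_0(Q))$. The first estimate in \eqref{goodE} now follows from Proposition \ref{prop:low} applied to each $q$, and the second from Proposition \ref{prop:up} applied to $Q$.
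\end{proof}

\subsection{Proof of the linearization result}

\begin{theorem}\label{theo:lin}
Let $Q$ be a good square of level $k$, and let $k'=(1-\delta)k$ be a level with
\begin{equation}\label{delta}
 k^{-1/20}\le\delta\le2k^{-1/20}.
\end{equation}
Let $N_q$ be given by Lemma \ref{lem:noise}(a) for $p=P(Q)$, and put $y_q:=N_q/(\kappa\sqrt{k'})$. Then
\begin{equation}\label{lin}
 \av{\omega(|z_q-y_q|)}\les\delta^{7/5},\qquad|y_q|\les h\sqrt\delta,\qquad\av{y_q\otimes y_q}=\frac\delta2\Id+O(\delta^2).
\end{equation}
\end{theorem}

By \eqref{defw}, the first estimate says that $P(q)-P(Q)$ is close to the average gradient over $q$ of the solution of a linear Poisson equation. Its coefficient matrix is $\kappa\sqrt{k'}S^2/Z=-\kappa\sqrt{k'}\,\nabla^2G(p)$, and its source is the part of $\xi$ between the two levels.

\begin{proof}
The last two estimates are \eqref{cov}. In \eqref{twoscale}, bound $E(Q)$ from below by \eqref{goodE} and each $E(q)$ from above by Proposition \ref{prop:up}. Using \eqref{breg} and dividing by $Z$, we find
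\[
 \kappa\sqrt k-Ck^{2/5}\le\kappa\sqrt{k'}\,\big(1-\av{H(z_q)}+\av{z_q\cdot y_q}\big).
\]
Since $\sqrt{k/k'}\ge1+\frac\delta2$, $k^{-1/10}\le\delta^2$ and $\av{|y_q|^2}=\delta+O(\delta^2)$, this gives
\[
 \big\langle H(z_q)-z_q\cdot y_q+\tfrac12|y_q|^2\big\rangle\le C\delta^2 .
\]
We conclude by \eqref{young}, because $\av{|y_q|^3}\les h\delta^{3/2}\le\delta^{7/5}$.
\end{proof}

\section{Quantitative bounds on the displacement}\label{sec:disp}

\subsection{The iteration}

For $\beta\in\mathbb C$ we put
\[
 \lambda_\alpha(\beta):=-\frac\beta2+\frac\alpha4\,\beta(\beta-1),\qquad\lambda(\beta):=\lambda_3(\beta)=\frac{3\beta^2-5\beta}4 .
\]
Note that $\lambda(-\gamma/3)=\chi(\gamma)$. In the setting of Theorem \ref{theo:lin}, we say that $q$ is a \emph{small step} if $|z_q|\le\delta^{1/10}$.

\begin{lemma}\label{lem:step}
In the setting of Theorem \ref{theo:lin}, locally uniformly in $\beta\in\mathbb C$,
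\[
 \big\langle\1_{\{q\text{ is a small step}\}}\,(Z(q)/Z(Q))^\beta\big\rangle=1+\delta\,\lambda_{\alpha(P(Q))}(\beta)+O(\delta^{11/10}).
\]
\end{lemma}

\begin{proof}
If $q$ is not a small step, then $|z_q-y_q|\ge|z_q|/2$, and so $\omega(|z_q-y_q|)\ges\delta^{1/5}(1+|z_q|)$. By \eqref{lin}, these squares contribute $O(\delta^{6/5})$ to $\av{1+|z_q|}$. Let $\av{\cdot}'$ denote the average with these squares replaced by zero. From $\av{z_q}=0$, \eqref{lin} and the Cauchy--Schwarz inequality we get
\[
 \av{1}'=1+O(\delta^{6/5}),\qquad\av{z_q}'=O(\delta^{6/5}),\qquad\av{z_q\otimes z_q}'=\frac\delta2\Id+O(\delta^{6/5}).
\]
In particular $\av{|z_q|^3}'\les\delta^{11/10}$. It remains to average the expansion given by Lemma \ref{lem:G}, with $b=b_{P(Q)}$:
\[
 \Big(\frac{Z(q)}{Z(Q)}\Big)^\beta=1+\beta\,b\cdot z_q-\frac\beta2|z_q|^2+\frac{\beta(\beta-1)}2(b\cdot z_q)^2+O(|z_q|^3).\qedhere
\]
\end{proof}

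We now set up the iteration. Its data are a union $\Omega$ of squares of level $\bar k$, a target $\underline k\in[k_*,\bar k/4]$, and an exponent $\beta_0\le0$.

By Lemma \ref{lem:pigeon}, choose $k_0\in[\bar k/2,\bar k]$ such that the non-flat squares of level $k_0$ cover at most a fraction $\bar k^{-1/2}$ of $\Omega$. Let $\Omega_0$ be the union of the good squares of level $k_0$ in $\Omega$.

Suppose that $\Omega_i$, a union of good squares of level $k_i$, has been defined. Let $Z_i$ and $\alpha_i$ be the functions equal to $Z(Q)$ and $\alpha(P(Q))$ on each square $Q$ of that level. By Lemma \ref{lem:pigeon}, choose $k_{i+1}=(1-\delta_i)k_i$ satisfying \eqref{delta}, such that the non-flat squares of level $k_{i+1}$ carry at most a fraction $k_i^{-1/2}$ of the measure $Z_i^{\beta_0}dx$ on $\Omega_i$. Let $\Omega_{i+1}$ be the union of the squares of level $k_{i+1}$ in $\Omega_i$ which are good and are small steps.

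We stop at the first index $I$ with $k_I\le2\underline k$. Then $k_I\ge\underline k$, $I\le K$, and by \eqref{delta},
\begin{equation}\label{sums}
 \sum_{i<I}\delta_i^{11/10}\les\underline k^{-1/200},\qquad\sum_{l<i}\delta_l=\log\frac{k_0}{k_i}+O(\underline k^{-1/200}).
\end{equation}
Let $U_i(\beta):=\int_{\Omega_i}Z_i^\beta$. For real $\beta$, discarding squares only decreases $U_{i+1}$. So Lemma \ref{lem:step} gives
\[
 U_{i+1}(\beta)\le\int_{\Omega_i}\big(1+\delta_i\lambda_{\alpha_i}(\beta)+C\delta_i^{11/10}\big)Z_i^\beta .
\]
We have $\lambda_\alpha(1)=-\frac12$, and $\lambda_\alpha(\beta)\le\lambda(\beta)$ for $\beta\le0$ because $\alpha\le3$. By \eqref{sums},
\begin{equation}\label{Uup}
 U_i(1)\les\Big(\frac{k_i}{k_0}\Big)^{1/2}|\Omega|,\qquad U_i(\beta)\les\Big(\frac{k_0}{k_i}\Big)^{\lambda(\beta)}U_0(\beta)\quad\text{for }\beta\le0.
\end{equation}
If $\mathrm{Re}\,\beta=\beta_0$, the choice of $k_{i+1}$ also controls the discarded squares, and we obtain
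\begin{equation}\label{Urec}
 \Big|U_{i+1}(\beta)-\int_{\Omega_i}\big(1+\delta_i\lambda_{\alpha_i}(\beta)\big)Z_i^\beta\Big|\les\delta_i^{11/10}U_i(\beta_0)+\int_{\Omega_i\cap\NN}Z_i^{\beta_0}.
\end{equation}
In particular, taking $\beta=0$,
\begin{equation}\label{alive}
 |\Omega\setminus\Omega_I|\les\underline k^{-1/200}|\Omega|+K\,|\NN\cap\Omega|\qquad\text{if }\beta_0=0 .
\end{equation}

\subsection{The edges in a good square}

\begin{lemma}\label{lem:edges}
Let $Q$ be a good square of level $k$ and $Z=Z(Q)$. Then
\begin{equation}\label{mass}
 \big\langle\1_{\{q\text{ typical}\}}M(q)\big\rangle_{k-4h}\les\sqrt k\,Z^{-1/3}\les M(Q).
\end{equation}
Moreover, at least $(1-Ck^{-1/4})|Q|$ red points $X_i\in Q$ satisfy
\begin{equation}\label{length}
 k^{-3}\le Z^{1/3}d_i\le k^2 .
\end{equation}
\end{lemma}

\begin{proof}
For typical $q$ we have $T(q,p_q)\ge(1-|p_q|)M(q)\ges Z^{4/3}M(q)$. So the first inequality in \eqref{mass} follows from \eqref{goodE}.

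For $t\in(0,1]$ we have $G((1-t)p_q)\ges t^{3/4}$. By Proposition \ref{prop:low} and \eqref{goodE},
\[
 tM(Q)\ge\av{T(q,(1-t)p_q)}-\av{T(q,p_q)}\ge\sqrt k\,\big(ct^{3/4}-CZ\big).
\]
If $Z$ is below a small constant, we choose for $t$ a large multiple of $Z^{4/3}$. Otherwise we use $M(Q)=T(Q,0)\ges\sqrt k$. This proves the second inequality.

Now consider the red points in $q\setminus\partial^hq$, for the typical $q$ with $e(q)<1$. By Lemma \ref{lem:good} and Lemma \ref{lem:noise}(d), there are at least $(1-Ck^{-1/4})|Q|$ of them. For such a point $X_i$, let $x_i$ be the vector in the direction of its edge with length $\min(d_i,2^{k-5h})$. This initial piece of the edge lies in $q$. By \eqref{cone}, it contributes at least $cZ|S_{p_q}^{-1}x_i|$ to $|q|\,T(q,p_q)$, and all other contributions are nonnegative.

By \eqref{goodE}, all but $Ck^{-1/2}|Q|$ of these points therefore satisfy $|S_{p_q}^{-1}x_i|\le k/2$. For them $|x_i|\le k|S_{p_q}|<2^{k-5h}$, so $x_i$ is the whole edge and $d_i\le k|S_{p_q}|$. By Lemma \ref{lem:noise}(d), all but $C|Q|/k$ of them also satisfy $d_i\ge k^{-2}|S_{p_q}|$. Since $|S_{p_q}|\sim Z^{-1/3}$, this proves \eqref{length}.
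\end{proof}

\subsection{Proof of Theorem \ref{theo:clt}}

We run the iteration with $\Omega=\Lambda'$, $\bar k=K$, $\underline k=k_*$ and $\beta_0=0$. By \eqref{alive} and \eqref{event}, both $\Omega_0$ and $\Omega_I$ have measure $(1-o(1))n$. By \eqref{mass} and \eqref{event},
\begin{equation}\label{start}
 \int_{\Omega_0}Z_0^{-1/3}\les K^{-1/2}|j|(\R^2)\les n .
\end{equation}
Fix $t\in\R$, and let $L:=\log K$ and $\beta:=-\mathrm{i}t/(3\sqrt L)$. Since $Z_0\les1$, \eqref{start} implies $U_0(\beta)/n\to1$. By \eqref{Gasy} we have $|\lambda_{\alpha_i}(\beta)-\lambda(\beta)|\les|\beta|Z_i$, so \eqref{Urec} becomes
\[
 \big|U_{i+1}(\beta)-e^{\delta_i\lambda(\beta)}U_i(\beta)\big|\les|\beta|\,\delta_iU_i(1)+\delta_i^{11/10}n+|\NN| .
\]
By \eqref{Uup} we have $\sum_i\delta_iU_i(1)\les n$. With \eqref{sums} and \eqref{event}, the right-hand sides therefore add up to $o(n)$. Moreover,
\[
 \lambda(\beta)=\frac{5\,\mathrm{i}t}{12\sqrt L}-\frac{t^2}{12L},\qquad\sum_{i<I}\delta_i=L+O(L^{1/3}).
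\]
Since $\mathrm{Re}\,\lambda(\beta)\le0$, the errors are not amplified, and we obtain
\[
 \frac1n\int_{\Omega_I}\exp\Big(\frac{\mathrm{i}t}{\sqrt L}\Big(-\frac13\log Z_I-\frac5{12}L\Big)\Big)\ \longrightarrow\ e^{-t^2/12}.
\]
By L\'evy's theorem, under the uniform measure on $\Omega_I$, the variable $(-\frac13\log Z_I-\frac5{12}L)/\sqrt L$ converges in law to a centered Gaussian of variance $\frac16$.

By Lemma \ref{lem:edges}, each square $Q$ of $\Omega_I$ contains at least $(1-o(1))|Q|$ red points with
\[
 \log d_i=-\tfrac13\log Z(Q)+O(\log k_*).
\]
Together these account for $(1-o(1))n$ of the $n$ red points. Since $\log k_*=o(\sqrt L)$ and $L=\log\log n+O(1)$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{theo:mom}}

{\sc Step 1.} {\sc The lower bound.} Let $\gamma>0$ and $\beta:=-\gamma/3$. We run the iteration with $\Omega=\Lambda'$, $\bar k=K$, $\underline k=k_*$ and $\beta_0=\beta$, but we keep in $\Omega_0$ only the squares with $Z\ge c$. By \eqref{start}, we still have $|\Omega_0|\ge n/2$ if $c$ is small. Estimates \eqref{Uup} and \eqref{Urec} are not affected.

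By \eqref{Uup}, $U_i(2\beta)\le K^Cn$. So the Cauchy--Schwarz inequality and \eqref{event} bound the last term in \eqref{Urec} by $\delta_i^2n$.

Fix a small $\theta>0$. We have $\lambda_\alpha(\beta)\ge|\beta|/2$, and by \eqref{Gasy},
\[
 \lambda_{\alpha_i}(\beta)Z_i^\beta\ge(\chi(\gamma)-\theta)Z_i^\beta-C_\theta.
\]
Let $V_i:=U_i(\beta)/n$, so that $V_0\ges1$. As long as $V_i\ge V_0$, \eqref{Urec} gives
\[
 V_{i+1}\ge V_i+\delta_i\max\Big\{\frac{|\beta|}2V_i,\ (\chi(\gamma)-\theta)V_i-C_\theta\Big\}-C\delta_i^{11/10}V_i .
\]
Thus $V_i$ increases, and it exceeds $C_\theta/\theta$ once $\sum_{l<i}\delta_l$ exceeds a constant. From then on, $V_{i+1}\ge(1+(\chi(\gamma)-3\theta)\delta_i)V_i$. By \eqref{sums}, $V_I\ge K^{\chi(\gamma)-4\theta}$. Finally, \eqref{length} gives
\[
 \frac1n\sum_id_i^{\,\gamma}\ges k_*^{-3\gamma}\,V_I\ge K^{\chi(\gamma)-5\theta}.
\]

\medskip
{\sc Step 2.} {\sc Decay of the moments of the mass.} The upper bound for $\gamma=1$ is \eqref{AKT}, so let $0<\gamma<1$. Put
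\[
 \varkappa:=\frac\gamma2-\chi(\gamma)=\frac{\gamma(1-\gamma)}{12},\qquad\Phi(k):=\sum_{Q\text{ of level }k}|Q|\,M(Q)^\gamma .
\]
For a level $k\ge k_*^2$, let $\underline k:=k^{99/100}$ and $k^-:=\lfloor\underline k/2\rfloor$. We claim that
\begin{equation}\label{epoch}
 \Phi(k^-)\les(k^-/k)^\varkappa\,\Phi(k)+n .
\end{equation}
For each square $\Omega$ of level $k$, run the iteration with target $\underline k$ and $\beta_0=0$. Let $\Omega^*$ be the union of the typical sub-squares of the squares of $\Omega_I$. Their level is at least $k^-$. Let $M^-$ be the function equal to $M(q)$ on each square $q$ of level $k^-$.

We use in turn Jensen's inequality with the first half of \eqref{mass}, then \eqref{Uup}, and then the second half of \eqref{mass} with Jensen's inequality:
\[
 \int_{\Omega^*}(M^-)^\gamma\les\underline k^{\gamma/2}\,U_I\Big(-\frac\gamma3\Big)\les\Big(\frac{\underline k}{k}\Big)^{\varkappa}k^{\gamma/2}\,U_0\Big(-\frac\gamma3\Big)\les\Big(\frac{\underline k}{k}\Big)^{\varkappa}|\Omega|\,M(\Omega)^\gamma .
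\]
On the rest of $\Omega$, H\"older's inequality, \eqref{alive} and Lemma \ref{lem:good} give
\[
 \int_{\Omega\setminus\Omega^*}(M^-)^\gamma\les\underline k^{-(1-\gamma)/200}\,|\Omega|\,M(\Omega)^\gamma+\big(K|\NN\cap\Omega|\big)^{1-\gamma}\,|j|(\Omega)^\gamma .
\]
Here $\underline k^{-(1-\gamma)/200}\le(\underline k/k)^\varkappa$. By H\"older's inequality and \eqref{event}, the last terms add up over $\Omega$ to at most $n$. This proves \eqref{epoch}.

We start from $\Phi(K)\les nK^{\gamma/2}$, which follows from Jensen's inequality and \eqref{event}. After $O(\log\log K)$ applications of \eqref{epoch}, we reach a level $k\in[k_*,k_*^2]$ with
\[
 \Phi(k)\le nK^{\gamma/2-\varkappa+o(1)}=nK^{\chi(\gamma)+o(1)}.
\]

\medskip
{\sc Step 3.} {\sc From the mass to the edges.} Consider the red points with $d_i\le2^{k-h}$ that lie in $Q\setminus\partial^hQ$ for a regular square $Q$ of this level $k$. Their edges are contained in $Q$. By H\"older's inequality and $\mu(Q)\le2|Q|$, they contribute at most $2\Phi(k)$ to $\sum_id_i^\gamma$.

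By Lemma \ref{lem:noise}(d) and \eqref{event}, there are only $O(\eps^{1/9}n)$ other red points. By H\"older's inequality and \eqref{event}, they contribute at most $n$. Since $K\sim\log n$, the proof is complete. \qed

\subsection{Proof of Corollary \ref{cor}}

Item (i) follows from Theorem \ref{theo:clt}. For the other two, note that
\[
 \chi(\gamma\pm s)=\chi(\gamma)\pm s\chi'(\gamma)+\frac{s^2}{12}.
\]
Let $\gamma\in(0,1]$ and let $s>0$ be small. By Theorem \ref{theo:mom} with exponent $\gamma-s$, the edges shorter than $(\log n)^{\chi'(\gamma)-\theta}$ contribute to $\frac1n\sum_id_i^\gamma$ at most
\[
 (\log n)^{\chi(\gamma)-s\theta+s^2/12+o(1)}.
\]
For $s<12\theta$ this is a vanishing fraction of the whole sum. The case $\gamma=1$, where $\chi'(1)=\frac7{12}$, is (ii).

If $\gamma<1$, the exponent $\gamma+s$ gives the same conclusion for the edges longer than $(\log n)^{\chi'(\gamma)+\theta}$. So the proportion of edges with length between the two thresholds is at least
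\[
 (\log n)^{\chi(\gamma)-\gamma\chi'(\gamma)-\gamma\theta-o(1)}=(\log n)^{-\gamma^2/12-\gamma\theta-o(1)}.
\]
Let $\gamma_a:=6(a-\frac5{12})\in(0,1)$, so that $\chi'(\gamma_a)=a$ and $\gamma_a^2/12=3(a-\frac5{12})^2$. Taking $\gamma>\gamma_a$ close to $\gamma_a$ and $\theta<\chi'(\gamma)-a$ gives the lower bound in (iii). The upper bound is Markov's inequality with exponent $\gamma_a$. \qed

\end{document}
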